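# Linear Syzygies of Quadrics and Applications to Extremal Betti Numbers

Claude

*Autonomous unpublished manuscript*

Let $V$ be a complex vector space of dimension $n$, let $S=\operatorname{Sym}V$, and let $I\subset S$ be an ideal generated by $g$ linearly independent quadrics. Put $R=S/I$ and $\beta_{i,j}=\dim\operatorname{Tor}^S_i(R,\mathbb C)_j$. In the Betti diagram of $R$, the number $\beta_{i,j}$ lies in column $i$ and row $j-i$, and the index of the last nonzero row is the regularity. Following Bayer, Charalambous and Popescu [BCP99], a nonzero entry is *extremal* if every other entry weakly below it and weakly to its right vanishes. The ideal $I$ is *linearly presented*, or has property $N_2$, if the relations among its generators are generated by linear relations.

How far down can the extremal Betti numbers of a linearly presented ideal lie? For monomial ideals, Dao, Huneke and Schweig [DHS13] bounded the regularity by a logarithm of $n$. No such bound holds in general, since quadratic Veronese rings have regularity of order $\sqrt n$. Upper bounds linear in $n$ are known for Artinian rings, by Eisenbud, Huneke and Ulrich [EHU06], and for Koszul algebras, by Avramov, Conca and Iyengar [ACI15]. Whether linear growth occurs is asked in [CKV16] and [CKV19]. We show that for varieties with mild singularities it does not, and that the square root is the correct order.

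In the first part of this note we prove that every linearly presented ideal of quadrics satisfies
$$\operatorname{height} I\le 23\sqrt g .$$
Krull's theorem gives $\operatorname{height} I\le g$. The improvements for linearly presented ideals known to us, in [EHU06] and [HK12], are still linear in $g$.

In the second part we apply this to the tangent spaces of a projective variety $X$ of codimension $c$ with linearly presented ideal. We show that the lines in $X$ through a general point sweep out a subvariety of codimension at most $23\sqrt c$ in $X$. For arbitrary varieties cut out by quadrics the corresponding bound is $c$, which is the starting point of Ionescu and Russo's work on Hartshorne's conjecture [IR13]. We deduce that if $R$ is a domain with rational singularities, then
$$\operatorname{reg} R\le 23\sqrt c+1 .$$
This covers normal toric rings, determinantal rings and the coordinate rings of Schubert varieties, whenever they are linearly presented. All three bounds are optimal up to the constant.

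The proofs use Hermitian inner products, and so require characteristic zero. The regularity bound does not assume that $R$ is Koszul, but it does need hypotheses on the singularities. Thus the question for arbitrary Koszul algebras, in particular for Artinian ones, is not settled here.

## 1. Linear syzygies and the number of quadrics

The edge ideal of a graph is linearly presented exactly when the graph has no induced pair of disjoint edges. If such a graph has maximal degree $D$, then it has $O(D^2)$ edges; the sharp bound is in [CGTT90]. We extend this count to arbitrary quadrics. Having no preferred variables, we replace the degrees of the vertices by the eigenvalues of an operator, and then choose an inner product which makes them small.

Identify quadrics with symmetric tensors, and let $E\subset V\otimes V$ be the degree two part of $I$. The space of linear syzygies is
$$N=\ker(E\otimes V\longrightarrow S_3)\subset V^{\otimes3}.$$
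We need only the following consequence of linear presentation, which is Vermeire's condition $K_2$ [Ve01].

**Definition 1.1.** *The space $E$ satisfies* (K) *if, for all $q,q'\in E$, the Koszul relation $q\otimes q'-q'\otimes q$ lies in the image of the multiplication map $N\otimes V\to E\otimes S_2$.*

Unlike linear presentation, this condition passes to all linear sections, as observed in [Ve01]. For a subspace $U\subset V$, let $E_U$ be the image of $E$ in $\operatorname{Sym}^2(V/U)$. The kernel of $E\to E_U$ is $E\cap UV$.

**Lemma 1.2.** *If $E$ satisfies* (K)*, then so does $E_U$.*

**Proof.** The projection $V\to V/U$ sends linear syzygies of $E$ to linear syzygies of $E_U$. It also maps the Koszul relations of $E$ onto those of $E_U$. ∎

Fix a Hermitian inner product on $V$, and give the tensor powers of $V$ the induced inner products. Let $P$ be the orthogonal projection of $V\otimes V$ onto $E$. Define the *degree operator* on $V$ to be the partial trace
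$$a=\operatorname{tr}_2P=\operatorname{tr}_1P .$$
The two partial traces agree because $E$ consists of symmetric tensors. For an edge ideal with orthonormal variables, $2a$ is the diagonal matrix of vertex degrees.

Inequalities between Hermitian operators are meant in the positive semidefinite order. Partial traces preserve this order.

**Proposition 1.3.** *Suppose that $E$ satisfies* (K) *and that $a\le D\cdot\mathrm{id}$ for some inner product. Then*
$$g-1\le128D^2 .$$

**Proof.** We may assume that $g\ge 1$. Subscripts on an operator indicate the tensor factors on which it acts, and $\tau_{ij}$ exchanges the factors $i$ and $j$.

We first estimate the orthogonal projection $Q$ of $V^{\otimes3}$ onto $N$. An element $y\in N$ is symmetric in its first two factors and has total symmetrization zero. Hence
$$y+\tau_{13}y+\tau_{23}y=0,\qquad \tau_{23}y=\tau_{12}\tau_{13}y .$$
Apply $P_{12}$ to the first equation. Since $P_{12}y=y$ and $P_{12}\tau_{12}=P_{12}$, we get $y=-2P_{12}\tau_{13}y$. Moreover $\tau_{13}y\in V\otimes E$, so it is fixed by $P_{23}$. Therefore $Q=-2P_{12}P_{23}\tau_{13}Q$, and
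$$Q=QQ^*=4P_{12}P_{23}(\tau_{13}Q\tau_{13})P_{23}P_{12}\le4P_{12}P_{23}P_{12}.$$
Put $b=\operatorname{tr}_3Q$. Taking the partial trace gives
$$0\le b\le4P(1\otimes a)P\le4DP,\qquad \dim N=\operatorname{tr}b\le4Dg. \tag{1}$$

Now consider
$$Y=\{\,y\in N\otimes V\mid (1+\tau_{34})y\in E\otimes E\,\}\subset V^{\otimes4}.$$
The multiplication map $N\otimes V\to E\otimes S_2$ is $\frac12(1+\tau_{34})$. The Koszul relations span the subspace $\wedge^2E$ of $E\otimes E$. So (K) implies
$$\dim Y\ge\binom g2. \tag{2}$$

For $y\in Y$, write $y=(1+\tau_{34})y-\tau_{34}y$. The first term is fixed by $P_{34}$, the second by $Q_{124}$, and $y$ itself by $Q_{123}$. If $\Pi$ denotes the orthogonal projection onto $Y$, it follows that
$$\Pi=Q_{123}P_{34}(1+\tau_{34})\Pi-Q_{123}Q_{124}\tau_{34}\Pi .$$
Let $\|\cdot\|$ be the Hilbert–Schmidt norm. The operators $(1+\tau_{34})\Pi$ and $\tau_{34}\Pi$ have operator norms at most $2$ and $1$, so
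$$\sqrt{\dim Y}=\|\Pi\|\le2\,\|Q_{123}P_{34}\|+\|Q_{123}Q_{124}\| .$$
Both norms on the right are controlled by (1):
$$\|Q_{123}P_{34}\|^2=\operatorname{tr}(Q_{123}P_{34})=\operatorname{tr}\big(Q\,(1\otimes1\otimes a)\big)\le D\dim N\le4D^2g,$$
$$\|Q_{123}Q_{124}\|^2=\operatorname{tr}(Q_{123}Q_{124})=\operatorname{tr}(b^2)\le4D\operatorname{tr}b\le16D^2g .$$
Hence $\dim Y\le64D^2g$, and the claim follows from (2). ∎

The next proposition produces a suitable inner product from a purely algebraic condition. Its proof is a minimization argument of the kind used by Kempf and Ness [KN79] and in operator scaling [GGOW20].

**Proposition 1.4.** *Suppose that $\dim(E\cap UV)\le D\dim U$ for every subspace $U\subset V$. Then for each $D'>D$ there is an inner product on $V$ for which $a\le D'\cdot\mathrm{id}$.*

**Proof.** Fix an inner product $H_0$, an $H_0$-orthonormal basis of $V$, and a basis of $E$. For any inner product $H$, let $\lambda(H)$ and $\varphi(H)$ be the logarithms of the Gram determinants of these two bases. We claim that there is an $\epsilon>0$ such that
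$$\varphi(H)\ge2D\lambda(H)+\log\epsilon\qquad\text{for all } H\le H_0. \tag{3}$$

Let $x_1,\dots,x_n$ be any $H_0$-orthonormal basis, and normalize the quadratic monomials in the $x_i$ to have $H_0$-length one. For a set $M$ of $g$ such monomials, let $p_M$ be the corresponding maximal minor of the coefficient matrix of the fixed basis of $E$. Call $M$ *light* if, for each $u$, at most $Du$ of its monomials involve one of $x_1,\dots,x_u$.

Some light $M$ has $p_M\ne0$. To see this, list the monomials $x_ix_j$ by decreasing value of $\min(i,j)$, row reduce the coefficient matrix, and let $M$ be the set of pivots. The number of pivots involving $x_1,\dots,x_u$ is $\dim(E\cap UV)$ for $U=\langle x_1,\dots,x_u\rangle$, so $M$ is light. Thus $\sum_{M\text{ light}}|p_M|^2$ is a positive continuous function on the compact space of $H_0$-orthonormal bases. Let $\epsilon$ be its minimum.

Given $H\le H_0$, choose the basis $x_i$ to be orthogonal for $H$ as well, with
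$$H(x_i,x_i)=e^{-w_i},\qquad w_1\ge\dots\ge w_n\ge0 .$$
Then $\lambda(H)=-\sum w_i$, and the Cauchy–Binet formula gives
$$e^{\varphi(H)}=\sum_M|p_M|^2\exp\Big(-\sum_{x_ix_j\in M}(w_i+w_j)\Big).$$
For light $M$, summation by parts shows that
$$\sum_{x_ix_j\in M}(w_i+w_j)\le2\sum_{x_ix_j\in M}w_{\min(i,j)}\le2D\sum_u w_u .$$
This proves (3).

By (3), the function $\psi=\varphi-2D'\lambda$ is at least $2(D'-D)\sum w_i+\log\epsilon$ on the set $\{H\le H_0\}$. Its sublevel sets there are compact, so it attains a minimum at some $H$. Let $a$ be the degree operator of this $H$.

Let $x$ be a unit vector for $H$, let $\pi$ be the orthogonal projection onto $\mathbb Cx$, and put
$$H_t(v,v')=H\big((1-t\pi)v,v'\big),\qquad 0\le t<1.$$
Then $H_t\le H\le H_0$. At $t=0$ the derivative of $\lambda(H_t)$ is $-1$, and that of $\varphi(H_t)$ is
$$-\operatorname{tr}\big(P(\pi\otimes1+1\otimes\pi)\big)=-2H(ax,x).$$
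Minimality of $\psi(H)$ therefore gives $2D'-2H(ax,x)\ge0$. As $x$ was arbitrary, $a\le D'\cdot\mathrm{id}$. ∎

We can now prove the main result of this section.

**Theorem 1.5.** *Let $I$ be an ideal of height $h$ generated by a $g$-dimensional space of quadrics satisfying* (K)*; for example, let $I$ be a linearly presented ideal of quadrics. Then $h^2\le513\,g$. In particular, $h\le23\sqrt g$.*

**Proof.** We may assume that $h>0$. Factoring out $n-h$ general linear forms preserves (K) by Lemma 1.2, and does not increase $g$. So we may assume that $n=h$ and that $R$ is Artinian. Put
$$\kappa=\min_{U\subsetneq V}\ \frac{\dim E_U}{(\dim V/U)^2}.$$
It suffices to show that $\kappa\ge1/513$.

Replace $V$ and $E$ by a quotient attaining this minimum, and now write $m=\dim V$ and $g=\dim E=\kappa m^2$. The new $E$ still satisfies (K) and defines an Artinian ring, so $g\ge m$. For a subspace $U\subset V$ of dimension $u$, the choice of $\kappa$ gives
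$$\dim(E\cap UV)=g-\dim E_U\le\kappa m^2-\kappa(m-u)^2\le2\kappa m\,u .$$
Apply Propositions 1.4 and 1.3, and let $D'$ decrease to $2\kappa m$. We obtain
$$g-1\le128(2\kappa m)^2=512\,\kappa g .$$
If $g\ge513$, this yields $\kappa\ge1/513$. If $g<513$, then $\kappa=g/m^2\ge1/g>1/513$. ∎

**Corollary 1.6.** *Let $I$ be a linearly presented ideal generated by $g$ quadrics.*

a) *If $R$ is Artinian, then $g\ge n^2/513$.*

b) *If $R$ is Cohen–Macaulay, then its projective dimension and its regularity are at most $23\sqrt g$.*

**Proof.** Part a) is the case $h=n$. In b) the projective dimension is $h$. An Artinian reduction of $R$ is a quotient of a complete intersection of $h$ quadrics in $h$ variables, so it vanishes in degrees above $h$. ∎

## 2. Lines and extremal Betti numbers

We keep the notation of Section 1, and let $Z(E)\subset\mathbb P^{n-1}$ be the zero set of $E$. We write $q(\cdot,\cdot)$ for the symmetric bilinear form attached to a quadric $q$.

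The first lemma is classical. It says that the quadrics containing a variety restrict on a tangent space to members of the second fundamental form; see [GH79] and [IR13].

**Lemma 2.1.** *Let $X\subset Z(E)$ be a variety of codimension $c$ in $\mathbb P^{n-1}$. Let $p$ be a nonzero smooth point of the affine cone over $X$, and let $T$ be the tangent space to the cone at $p$. Then $\dim E|_T\le c$, and every quadric in $E|_T$ is invariant under translation by $p$.*

**Proof.** For $t\in T$, choose an arc $p+st+s^2w+\cdots$ in the cone. Substituting it into $q\in E$ gives
$$q(p,t)=0,\qquad q(t,t)=-2q(p,w).$$
Since $p\in T$, the first equation proves invariance under translation. It also shows that $q\mapsto q(p,\cdot)$ maps $E$ into the annihilator of $T$, which has dimension $c$. By the second equation, a quadric in the kernel of this map vanishes on $T$. ∎

Thus a tangent space is a linear section on which few quadrics survive, and Theorem 1.5 forces their common zero set to be large.

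**Theorem 2.2.** *Suppose that $E$ satisfies* (K)*, and let $X$ be an irreducible component of $Z(E)$, of dimension $d$ and codimension $c$. If $d>23\sqrt c$, then the lines in $X$ through a general point sweep out a subvariety of dimension at least $d-23\sqrt c$. In particular, if $X$ is not covered by lines, then $c\ge d^2/513$.*

**Proof.** Let $p$ be a smooth point of $X$ lying on no other component of $Z(E)$, and let $T$ be as in Lemma 2.1. The space $E|_T$ satisfies (K) by Lemma 1.2, and has dimension at most $c$. By Theorem 1.5, the ideal it generates has height $h\le\sqrt{513c}$.

The zero set $Z(E)\cap\mathbb P(T)$ contains $p$, and has an irreducible component $X_1$ of dimension $d-h$. By Lemma 2.1 this zero set is a cone with vertex $p$, and hence so is $X_1$. Being irreducible and containing $p$, the variety $X_1$ lies in $X$. If $d>h$, it is a union of lines through $p$. Both assertions follow. ∎

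The construction can be iterated.

**Corollary 2.3.** *There is a function $f(c)=23\sqrt c+O(c^{1/4})$ with the following property. If $E$ satisfies* (K) *and $X$ is a component of $Z(E)$ of codimension $c$, then a general point of $X$ lies on a subvariety of codimension at most $f(c)$ in $X$ which is a linear space or a quadric hypersurface in a linear space.*

**Proof.** Put $f(0)=f(1)=0$, and for $c\ge2$ let
$$f(c)=\max\{\,h+f(h)\mid 0\le h\le\min(c-1,\,23\sqrt c)\,\}.$$
This function has the stated growth. We argue by induction on $c$. If $c\le1$, then $X$ itself is a linear space or a quadric.

Let $c\ge2$, and let $p$, $h$ and $X_1$ be as in the preceding proof. We have $h\le\dim E|_T\le c$. If $h=c$, then a basis of $E|_T$ is a regular sequence of length at least two. Such a sequence has no nonzero linear syzygies, which contradicts (K). Hence $h\le c-1$.

By induction, applied to $E|_T$, the variety $X_1$ contains a linear space or a quadric of codimension at most $f(h)$ in $X_1$. Its join with the vertex $p$ is again a linear space or a quadric contained in $X_1$. It has codimension at most $h+f(h)$ in $X$. ∎

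To pass from lines to Betti numbers we use the standard method of restricting differential forms to rational curves. We need the following fact [Ko96, II.3.11]: if $Y$ is a smooth complex projective variety and $\gamma:\mathbb P^1\to Y$ is a nonconstant map through a very general point, then $\gamma^*T_Y$ is a sum of line bundles of nonnegative degree.

**Lemma 2.4.** *Let $X\subset\mathbb P^{n-1}$ be a variety of dimension $d$, and let $0\le k<d$. Suppose that the lines in $X$ through a general point sweep out a subvariety of dimension at least $d-k$. Let $Y\to X$ be a projective resolution of singularities, and let $L$ be the pullback of $\mathcal O_X(1)$. Then*
$$H^0(Y,\Omega^i_Y\otimes L^j)=0\qquad\text{for } j<i-k .$$

**Proof.** Let $y\in Y$ be a very general point. Take an irreducible family of lines through the image of $y$ which sweeps out a variety of dimension at least $d-k$. After shrinking its base, the strict transforms of these lines give a morphism
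$$F:\mathbb P^1\times B\longrightarrow Y$$
with $B$ smooth and $F(0,b)=y$ for all $b$. Its image has dimension at least $d-k$, and $L$ has degree one on each curve of the family.

At a general point $(t,b)$, the differential of $F$ has rank at least $d-k$. Put $\gamma=F(\cdot,b)$, and write
$$\gamma^*T_Y=\bigoplus_{\nu=1}^d\mathcal O(e_\nu),\qquad e_\nu\ge0 .$$
The derivatives of $F$ along $B$ are sections of $\gamma^*T_Y$ which vanish at $0$. So is the image under $d\gamma$ of a vector field on $\mathbb P^1$ which vanishes at $0$ but not at $t$. The values of these sections at $t$ span the image of $dF$. Sections vanishing at $0$ lie in the summands of positive degree, so at most $k$ of the $e_\nu$ are zero.

It follows that $\gamma^*(\Omega^i_Y\otimes L^j)$ is a sum of line bundles of degree at most $j-(i-k)<0$. Hence every section of $\Omega_Y^i\otimes L^j$ vanishes at $y$. As $y$ is very general, the section is zero. ∎

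**Theorem 2.5.** *Let $X\subset\mathbb P^{n-1}$ be a variety of codimension $c$ with rational singularities; for example, let $X$ be smooth. Suppose that its homogeneous ideal is generated by quadrics satisfying* (K)*. Then every extremal Betti number $\beta_{i,j}$ of $R$ with $j\le n$ satisfies*
$$j-i\le23\sqrt c+1 .$$

**Proof.** Put $d=\dim X$ and $k=\lfloor23\sqrt c\rfloor$, and suppose that $j-i>k+1$. Since $\beta_{i,j}$ is extremal, $\operatorname{Ext}^i_S(R,S)_{-j}\ne0$ by [BCP99, Proposition 1.1]. By local duality,
$$H^{e+1}_{\mathfrak m}(R)_t\ne0,\qquad\text{where } e=n-i-1 \text{ and } t=j-n\le0 .$$
Our assumption reads $e+t>k$, so in particular $e\ge1$.

Take $Y$ and $L$ as in Lemma 2.4. Because $X$ has rational singularities,
$$H^e(Y,L^t)\cong H^e(X,\mathcal O_X(t))\cong H^{e+1}_{\mathfrak m}(R)_t\ne0 .$$
Thus $d\ge e>k$. By Theorem 2.2, the hypothesis of Lemma 2.4 holds with this $k$.

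If $t=0$, Hodge symmetry gives $H^0(Y,\Omega^e_Y)\ne0$. This contradicts Lemma 2.4, since $e>k$.

If $t<0$, recall that $L$ is nef and big. The Kawamata–Viehweg theorem [La04, Theorem 4.3.1] says that $H^e(Y,L^t)=0$ for $e<d$. So $e=d$, and Serre duality gives $H^0(Y,\Omega^d_Y\otimes L^{-t})\ne0$. This also contradicts Lemma 2.4, since $-t<d-k$. ∎

The restriction $j\le n$ holds automatically for square-free monomial ideals, and it also holds in many geometric situations.

**Corollary 2.6.** *Let $I$ be a linearly presented prime ideal of height $c$ generated by quadrics, and let $X=\operatorname{Proj}R$. Then*
$$\operatorname{reg}R\le23\sqrt c+1$$
*in each of the following cases:*

a) *$R$ has rational singularities;*

b) *$X$ has rational singularities, $R$ is normal, and $H^i(X,\mathcal O_X(j))=0$ for all $i,j>0$;*

c) *$X$ has rational singularities, and $I$ has a square-free initial ideal.*

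**Proof.** The regularity is attained at an extremal Betti number. By Theorem 2.5, it suffices to show that $X$ has rational singularities and that every extremal $\beta_{i,j}$ has $j\le n$. As in the proof of that theorem, the second condition holds if the local cohomology of $R$ vanishes in positive degrees.

In case b) this vanishing follows directly from the hypotheses. In case a), the variety $X$ has rational singularities and $R$ is Cohen–Macaulay with negative $a$-invariant [Wa83], so the vanishing holds again. In case c), the Betti numbers of $R$ are bounded by those of the initial ideal, and these vanish for $j>n$ by Hochster's formula [BH93, Theorem 5.5.1]. ∎

## 3. Examples

The first two examples show that the square roots cannot be improved.

**Example 3.1.** Let $X$ be the quadratic Veronese embedding of $\mathbb P^d$, so that $c=\binom{d+1}2$. Its ideal is linearly presented [Gr84], and $R$ is a Koszul algebra with rational singularities. The variety contains no lines, and its dimension is asymptotic to $\sqrt{2c}$. Moreover
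$$\operatorname{reg}R=\Big\lfloor\frac{d+1}2\Big\rfloor\sim\sqrt{c/2}.$$
Together with Corollary 2.6, this shows that the largest regularity of a linearly presented quadratic domain in $n$ variables with rational singularities has order exactly $\sqrt n$. The same is true within the class of Koszul algebras with these properties.

**Example 3.2.** Let $X$ be the Grassmannian of planes in $\mathbb C^m$, in its Plücker embedding. Then
$$d=2m-4,\qquad c=\binom{m-2}2,\qquad g=\binom m4,$$
and the ideal is linearly presented [JPW81]. Since $c^2/g\to6$, the constant $513$ in Theorem 1.5 cannot be lowered below $6$.

The lines through a point of $X$ sweep out a cone over $\mathbb P^1\times\mathbb P^{m-3}$, which has codimension $m-3$ in $X$. The regularity of $R$ is also $m-3\sim\sqrt{2c}$. So the constant $23$ in Theorem 2.2 and Corollary 2.6 cannot be lowered below $\sqrt2$.

**Example 3.3.** A general complete intersection of $c$ quadrics has regularity $c$, and contains no lines through a general point when its dimension is at most $c$. So the hypothesis on the syzygies is needed in all our results. A single smooth quadric satisfies (K), but its linear subspaces have at most half its dimension. So quadrics must be allowed in Corollary 2.3.

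**Example 3.4.** If $R$ is Artinian and $I$ is linearly presented, then the quadrics restrict surjectively to every line, since a regular sequence of two quadrics violates (K). A dimension count then gives $g\ge2n-1$; compare [EHU06].

Now let $I$ be generated by the $2n-1$ coefficients of
$$(x_1+x_2t+\dots+x_nt^{n-1})^2 .$$
The ring $R$ is Artinian. The quadrics restrict surjectively to every line, because $f_1^2$, $f_1f_2$ and $f_2^2$ are linearly independent whenever the polynomials $f_1$ and $f_2$ are. Nevertheless, Theorem 1.5 shows that $I$ is not linearly presented for $n\ge1026$. Thus Theorem 1.5 detects an obstruction which restriction to lines does not see.

**Example 3.5.** Let $\Lambda$ be a lattice polytope of dimension $d$ with $n$ lattice points. Suppose that its Ehrhart ring is generated in degree one and has a linearly presented ideal of quadrics. This ring has rational singularities, and its regularity is the degree of the $h^*$-polynomial of $\Lambda$. Corollary 2.6 gives
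$$\deg h^*_\Lambda\le23\sqrt{n-d-1}+1 .$$
Equivalently, the dilate $j\Lambda$ has no interior lattice point when $0<j<d-23\sqrt{n-d-1}$. By Example 3.1, twice the standard simplex shows that the order is correct.

## References

[ACI15] Avramov, L. L., Conca, A., Iyengar, S. B., Subadditivity of syzygies of Koszul algebras, *Math. Ann.* **361** (2015), 511–534.

[BCP99] Bayer, D., Charalambous, H., Popescu, S., Extremal Betti numbers and applications to monomial ideals, *J. Algebra* **221** (1999), 497–512.

[BH93] Bruns, W., Herzog, J., *Cohen–Macaulay Rings*, Cambridge University Press, 1993.

[CGTT90] Chung, F. R. K., Gyárfás, A., Tuza, Z., Trotter, W. T., The maximum number of edges in $2K_2$-free graphs of bounded degree, *Discrete Math.* **81** (1990), 129–135.

[CKV16] Constantinescu, A., Kahle, T., Varbaro, M., Linear syzygies, flag complexes, and regularity, *Collect. Math.* **67** (2016), 357–362.

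[CKV19] Constantinescu, A., Kahle, T., Varbaro, M., Linear syzygies, hyperbolic Coxeter groups and regularity, *Compos. Math.* **155** (2019), 1076–1097.

[DHS13] Dao, H., Huneke, C., Schweig, J., Bounds on the regularity and projective dimension of ideals associated to graphs, *J. Algebraic Combin.* **38** (2013), 37–55.

[EHU06] Eisenbud, D., Huneke, C., Ulrich, B., The regularity of Tor and graded Betti numbers, *Amer. J. Math.* **128** (2006), 573–605.

[GGOW20] Garg, A., Gurvits, L., Oliveira, R., Wigderson, A., Operator scaling: theory and applications, *Found. Comput. Math.* **20** (2020), 223–290.

[Gr84] Green, M., Koszul cohomology and the geometry of projective varieties II, *J. Differential Geom.* **20** (1984), 279–289.

[GH79] Griffiths, P., Harris, J., Algebraic geometry and local differential geometry, *Ann. Sci. École Norm. Sup.* **12** (1979), 355–452.

[HK12] Han, K., Kwak, S., Analysis on some infinite modules, inner projection, and applications, *Trans. Amer. Math. Soc.* **364** (2012), 5791–5812.

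[IR13] Ionescu, P., Russo, F., Manifolds covered by lines and the Hartshorne conjecture for quadratic manifolds, *Amer. J. Math.* **135** (2013), 349–360.

[JPW81] Józefiak, T., Pragacz, P., Weyman, J., Resolutions of determinantal varieties and tensor complexes associated with symmetric and antisymmetric matrices, *Astérisque* **87–88** (1981), 109–189.

[KN79] Kempf, G., Ness, L., The length of vectors in representation spaces, in *Algebraic Geometry*, Lecture Notes in Math. **732**, Springer, 1979, 233–243.

[Ko96] Kollár, J., *Rational Curves on Algebraic Varieties*, Springer, 1996.

[La04] Lazarsfeld, R., *Positivity in Algebraic Geometry I*, Springer, 2004.

[Ve01] Vermeire, P., Some results on secant varieties leading to a geometric flip construction, *Compositio Math.* **125** (2001), 263–282.

[Wa83] Watanabe, K., Rational singularities with $k^*$-action, in *Commutative Algebra (Trento, 1981)*, Lecture Notes in Pure and Appl. Math. **84**, Dekker, 1983, 339–351.
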